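\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}
\def\proof{\noindent{\bf Proof.}\ \ }
\def\endproof{{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}

\begin{document}
\title{On optimized barriers and the extreme singular values of random matrices with heavy tails}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove non-asymptotic versions of the Bai-Yin Theorem, with sharp constants, for $N\times n$ matrices with independent heavy-tailed entries. Under a fourth moment assumption, the deviations of the smallest singular value below $\sqrt N-\sqrt n$ have the Tracy-Widom scale and tail for all $N>n$, including almost square matrices. With $2<q<4$ moments an additional error term appears, and we find its order. With $q>4$ moments we bound both extreme singular values with the Bai-Yin constant and with the optimal probability.
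\end{abstract}

\section{Introduction}
This article concerns the accuracy with which the Bai-Yin Theorem \cite{BY} describes a random matrix of a given size, when its entries have only a few moments. The classical statement is the following.

\begin{Theorem}
Let $A$ be an $N\times n$ matrix whose entries are independent copies of a centered random variable with variance $1$ and a finite fourth moment. If $N\to\infty$ and $n/N\to\beta\in(0,1)$, then almost surely
$$
s_{\min}(A)/\sqrt N\to 1-\sqrt\beta,\qquad s_{\max}(A)/\sqrt N\to 1+\sqrt\beta .
$$
\end{Theorem}

Mendelson and Paouris \cite{MP} found a non-asymptotic counterpart. If the entries are i.i.d.\ and symmetric, have $q>4$ moments, and $\beta=n/N$, then the singular values of $A/\sqrt N$ lie in $[1-c_4\sqrt\beta,1+c_4\sqrt\beta]$ with probability at least $1-c_2/(\beta n^{c_3})$. Since $c_4$ is unspecified, the lower bound is informative only for small $\beta$, while the probability estimate is void when $\beta$ is very small. We remove both restrictions, and require neither symmetry nor identical distributions.

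\begin{Assumption}\label{ass}
The entries $\xi_{ij}$ of the $N\times n$ matrix $A$ are real and independent, and
$\E\xi_{ij}=0$, $\E\xi_{ij}^2=1$, $\E|\xi_{ij}|^q\le L$.
\end{Assumption}

\noindent{\bf Sharp Quantitative Bai-Yin Theorem.} Given $q>4$, $L\ge1$ and $0<\eps\le1$, there are $c_1,c_2>0$, depending only on these parameters, with the following property. If $N\ge n$, $\beta=n/N$ and $A$ satisfies Assumption \ref{ass}, then with probability at least $1-c_1e^{-c_2n}-c_1(nN)^{1-q/4}$,
$$
1-(1+\eps)\sqrt\beta\le \frac{s_{\min}(A)}{\sqrt N}\le\frac{s_{\max}(A)}{\sqrt N}\le 1+(1+\eps)\sqrt\beta .
$$

Both terms in the probability estimate are necessary (Section \ref{sec:examples}). The lower bound follows from a much more accurate statement, which addresses the next question.

\begin{Question}\label{qu}
For given $N>n$, how far below $\sqrt N-\sqrt n$ can $s_{\min}(A)$ be, and with what probability? How does the answer depend on $q$?
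\end{Question}

The benchmark is the gaussian matrix. Set
$$
\sigma=\Big(\frac1{\sqrt n}-\frac1{\sqrt N}\Big)^{1/3}.
$$
In the gaussian case $2(\sqrt N-\sqrt n-s_{\min})/\sigma$ converges to the Tracy-Widom law when $n$ and $N-n$ tend to infinity (see \cite{BF,FS}). The upper tail of that law is $\exp(-(2/3+o(1))t^{3/2})$. Thus the best one can hope for is a bound of $\exp(-ct^{3/2})$ on a deviation of size $t\sigma$.

Earlier work on Question \ref{qu} is of three kinds. The first gives non-asymptotic bounds under weak assumptions, but not the sharp constant. The line of research that followed \cite{MP}, on matrices with independent rows, includes \cite{SV,KM,T2}. For independent entries, $s_{\min}\gtrsim\sqrt N-\sqrt{n-1}$ in all dimensions, by Rudelson and Vershynin \cite{RV} in the subgaussian case and by Dabagia and Fernandez \cite{DF} under $q>2$ moments.

The second kind consists of limit theorems for a fixed aspect ratio. Tikhomirov \cite{T1} showed that two moments suffice for the limit of $s_{\min}/\sqrt N$; see also \cite{CT}. Bao, Lee and Xu \cite{BLX} determined the fluctuations of $s_{\min}$ for a class of symmetric laws with a density and an exact power tail of index $q\in(2,4)$. They discovered a shift of relative size $N^{1-q/2}$, which exceeds the Tracy-Widom scale when $q<10/3$. For the Tracy-Widom limit of $s_{\max}$ see \cite{DY}.

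The third kind gives non-asymptotic bounds on the Tracy-Widom scale, but for light tails. Feldheim and Sodin \cite{FS} proved such bounds for symmetric subgaussian entries; they have the correct scale when $n/N$ stays away from $0$ and $1$. Brailovskaya and van Handel \cite{BvH2} treated $s_{\max}$ in all dimensions, for symmetric entries whose moments are dominated by the gaussian ones. Their universality principle \cite{BvH1} gives sharp constants for far more general models, with errors well above the Tracy-Widom scale.

Our main result is that four moments give the gaussian answer in every dimension, and that fewer moments cost one explicit term.

\medskip
\noindent{\bf Theorem A.} Let $N>n$ and let $A$ satisfy Assumption \ref{ass}.
\begin{description}
\item{1.} If $q\ge4$, then for every $t\ge0$,
$$
Pr\big(s_{\min}(A)<\sqrt N-\sqrt n-t\sigma\big)\le c_1\exp(-c_2t^{3/2}),
$$
where $c_1,c_2>0$ depend only on $L$.
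\item{2.} If $2<q<4$, $1<\nu<q/(4-q)$ and $N\le n^\nu$, then for every $t\ge0$,
$$
Pr\Big(s_{\min}(A)<\sqrt N-\sqrt n-t\Big[\sigma+\frac{\sqrt N-\sqrt n}{(nN)^{(q-2)/4}}\Big]\Big)\le c_1\exp(-c_2t),
$$
where $c_1,c_2>0$ depend only on $q$, $L$ and $\nu$.
\end{description}

For example, if $n<N\le2n$ and $q>2$, then with probability at least $0.99$,
$$
s_{\min}(A)\ge(\sqrt N-\sqrt n)\Big(1-C\big[(N-n)^{-2/3}+n^{1-q/2}\big]\Big).
$$
The scale and the exponent $3/2$ in part 1 are optimal. To our knowledge, that estimate is new even for random signs when $N/n$ is close to $1$. The error in part 2 is optimal already for $N=2n$. The exponent $q/(4-q)$ is optimal as well: beyond it, even $s_{\min}\ge\sqrt N-C\sqrt n$ fails.

A single large entry can increase $s_{\max}$, so at the upper edge a polynomial term cannot be avoided.

\medskip
\noindent{\bf Theorem B.} Let $N\ge n$ and let $A$ satisfy Assumption \ref{ass} with $q>4$. For every $1\le t\le\sqrt n$,
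$$
Pr\big(s_{\max}(A)>\sqrt N+\sqrt n+t\big)\le c_1e^{-c_2t^2}+c_1\min\Big\{(t\sqrt N)^{1-q/4},\frac{nN}{(t\sqrt N)^{q/2}}\Big\},
$$
where $c_1,c_2>0$ depend only on $q$ and $L$.
\medskip

Two points are left open. Theorem B does not reach the Tracy-Widom scale $n^{-1/6}$, and we do not claim that the tail $e^{-c_2t}$ in part 2 of Theorem A is optimal. Also, we use the independence of the entries, so the results of \cite{MP} on unconditional measures are outside our scope.

The proofs add the rows one at a time and keep a barrier outside the spectrum. This method is due to Batson, Spielman and Srivastava \cite{BSS}. It was applied to random matrices in \cite{SV}, and with asymptotically sharp constants by Chafa\"{\i} and Tikhomirov \cite{CT}. Here, at each step, the barrier is placed where it optimizes a prediction of the final edge. The resulting functional is a version of the $\ell_{1/2}$ regularizer of \cite{ALO}. It is related to Lehner's formula \cite{Leh}, and potentials from free probability have been used in discrepancy theory in \cite{WLZ,Kat}.

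Three further ingredients lead to Theorem A. An induction on $N$ keeps the barrier far from the spectrum until the last few rows, which gives the Tracy-Widom scale. A penalty on the diagonal of the resolvent replaces delocalization estimates when $q<4$. Finally, when $N\le2n$ the process starts from a square matrix, so that only $N-n$ steps contribute to the error.

Section \ref{sec:pre} collects standard tools. Section \ref{sec:row} studies the effect of one row, and Section \ref{sec:square} the resolvent of a square matrix. In Section \ref{sec:barriers} we run the two barriers, prove the theorems and give the examples that show sharpness.

\section{Preliminaries}\label{sec:pre}
We write $c,C$ for positive constants that depend only on $q$, $L$ and $\nu$ and need not be the same at each occurrence. The operator and Hilbert-Schmidt norms are $\|\cdot\|$ and $\|\cdot\|_{HS}$, and $\preceq$ is the positive semidefinite order. The rows of $A$ are $X_1,\dots,X_N$, we set $M_k=\sum_{i\le k}X_iX_i^T$, and $\E_k$ is the expectation conditioned on $X_1,\dots,X_k$. A generic row is denoted by $x=(\xi_j)_{j\le n}$.

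Since $L\ge1$, Assumption \ref{ass} for some $q>4$ implies it for $q=4$. In Sections \ref{sec:row}, \ref{sec:square} and \ref{sec:lower} we therefore assume that $2<q\le4$, and put $\alpha=q/2-1\in(0,1]$. Then for $s\ge0$,
\begin{equation}\label{eq:trunc}
\E\,\xi_j^2\min\{1,s\xi_j^2\}\le Ls^\alpha .
\end{equation}

We need Fuk's inequality \cite{Fuk}; the maximal form stated here follows from the usual one by stopping.

\begin{Theorem}\label{thm:fuk}
Let $r\ge2$ and let $(Y_i)$ be martingale differences whose conditional absolute moments of orders $2$ and $r$ are almost surely bounded by numbers $a_i$ and $b_i$. Then for $s>0$,
$$
Pr\Big(\max_k\Big|\sum_{i\le k}Y_i\Big|\ge s\Big)\le C_rs^{-r}\sum b_i+2\exp\Big(-c_rs^2\Big/\sum a_i\Big).
$$
\end{Theorem}

Burkholder's inequality gives $\|\sum Y_i\|_{L_r}^2\le C_r\sum\|Y_i\|_{L_r}^2$ for martingale differences and $r\ge2$. Hence, if $q\ge4$ and $B$ is a symmetric matrix,
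\begin{equation}\label{eq:quad}
\Big\|\sum_{i\ne j}B_{ij}\xi_i\xi_j\Big\|_{L_q}+\Big\|\sum_jB_{jj}(\xi_j^2-1)\Big\|_{L_{q/2}}\le C\|B\|_{HS}.
\end{equation}
For independent centered $Y_i$ and $1\le r\le2$ we use the von Bahr-Esseen inequality $\E|\sum Y_i|^r\le2\sum\E|Y_i|^r$ \cite{BE}.

The last tool is a variant of a distance estimate of Tao and Vu \cite{TV}.

\begin{Lemma}\label{lem:sb}
There is $0<\kappa_0\le1/2$, depending only on $q$ and $L$, such that for $0\preceq K\preceq I$,
$Pr(x^TKx\le\kappa_0\tr K)\le C\exp(-c\tr K)$.
\end{Lemma}

\proof
Choose $T=T(q,L)$ so that the event $\{|\xi_j|\le T\}$ has probability at least $1/2$ and, conditioned on it, $\xi_j$ has variance at least $1/2$. Let $J=\{j:|\xi_j|\le T\}$. By Chernoff's bound, $\sum_{j\in J}K_{jj}\ge\tr K/4$ with probability at least $1-e^{-\tr K/16}$. Condition on such a set $J$ and on the coordinates outside it. Then $F=|K^{1/2}x|$ is a convex $1$-Lipschitz function of independent variables in $[-T,T]$, and $\E F^2\ge\tr K/8$. Talagrand's inequality \cite{Tal} states that $Pr(|F-{\rm Med}\,F|\ge s)\le4\exp(-s^2/16T^2)$. It implies that ${\rm Med}\,F\ge(\tr K/8)^{1/2}-CT$, and the claim follows.
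\endproof

\section{The effect of one row}\label{sec:row}
Adding a row changes a resolvent by a ratio of two quadratic forms. The following lower bound for such a ratio does not involve third moments.

\begin{Lemma}\label{lem:ratio}
For $w\in\R^n$, $a>0$ and $B\succeq0$,
$$
\E\frac{\inr{w,x}^2}{a+x^TBx}\ge|w|^2\big(2-a-\tr B-4\|B\|\big)-4L\sum_jw_j^2B_{jj}^\alpha .
$$
\end{Lemma}

\proof
Let $\zeta_j$ be the centered version of $\xi_j\one_{\{B_{jj}\xi_j^2\le1\}}$, and put $z=\sum w_j\zeta_j$ and $\beta_j=\E\zeta_j\xi_j$. Then $\E\zeta_j^2\le1$, and by \eqref{eq:trunc},
$$
1-LB_{jj}^\alpha\le\beta_j\le1,\qquad B_{jj}\E\zeta_j^2\xi_j^2\le2LB_{jj}^\alpha+2B_{jj}.
$$
The ratio is at least $2z\inr{w,x}-z^2(a+x^TBx)$. Here $\E z\inr{w,x}=\sum w_j^2\beta_j$ and $\E z^2\le|w|^2$. By independence,
$$
\E z^2x^TBx\le|w|^2\tr B+2\sum_{i\ne j}w_i\beta_iB_{ij}w_j\beta_j+\sum_jw_j^2B_{jj}\E\zeta_j^2\xi_j^2 ,
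$$
and the middle term is at most $2\|B\||w|^2$.
\endproof

Fix $N>n$ and set $v=1-\sqrt{n/N}$ and $g=(nN)^{-1/2}$. If $q=4$ let $\gamma=b=0$ and $p=2$. If $q<4$, assume that $N\le n^\nu$ as in Theorem A, and let
$$
\gamma=g^\alpha,\qquad b=\frac{1+\alpha-\nu(1-\alpha)}2\in(0,\alpha),\qquad p=\frac{4\alpha}{b^2(1-\alpha)} .
$$
These choices ensure that $bp+1\le p$ and
\begin{equation}\label{eq:room}
\gamma\sqrt{N/n}\le n^{-b}.
\end{equation}

\begin{Definition}\label{def:pot}
For a positive definite $n\times n$ matrix $H$ let
$$
z_j=H_{jj}/g,\qquad V=\frac1n\sum_jz_j^p,\qquad\Psi(H)=\tr H+\gamma V,\qquad u=2-v-\Psi(H).
$$
Let $\Omega$ be the diagonal matrix with entries $\Omega_j=p\gamma z_j^{p-1}/(ng)$, so that $I+\Omega$ is the gradient of $\Psi$. For $1\le m\le N$ put
$$
W=mH(I+\Omega)H,\qquad\rho=\tr W,\qquad\mu=m\|H\|,\qquad\bar\mu=\max\{1,\mu\sqrt{n/N}\},
$$
and
$$
Z=m\Big[\Psi(H)-\Psi\Big(H-\frac{Hxx^TH}{v+x^THx}\Big)\Big].
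$$
\end{Definition}

\begin{Theorem}\label{thm:step}
There is $\kappa_1>0$, depending only on $q,L,\nu$, with the following property. Suppose that $\rho\le1$, $0<\theta\le1/2$ and $\theta m\gamma\le4$. Then
$$
\log\E e^{-\theta Z}\le\theta(\cE-\rho u),
$$
where one may always take
\begin{equation}\label{eq:crude}
\cE=C\big(m^{-1/2}+\theta+\gamma(1+\theta\sqrt m)n^{b/4}\big),
\end{equation}
and if $\theta\mu\le\kappa_1$ one may take
\begin{equation}\label{eq:fine}
\cE=C\big(\|H\|+\theta m\|H\|^2+\gamma\bar\mu^{b/2}\big).
\end{equation}
\end{Theorem}

\proof
Put $\tau=\mu+m\gamma V$ and $\chi=\min\{1,\tau\|H\|\}$. Since $He_je_j^TH\preceq H_{jj}H$ and $\sum\Omega_jH_{jj}=p\gamma V$,
\begin{equation}\label{eq:W}
W\preceq p\tau H,\qquad\|W\|\le p\chi,\qquad\tr(mH\Omega H)\le p\mu\gamma V .
\end{equation}

Let $R=x^THx$ and $Q=x^TWx$. The $j$-th diagonal entry of $H$ decreases by $(Hx)_j^2/(v+R)\le H_{jj}$, and the trace by at most $\|H\|$. Hence $Z\le\tau$. As $1-(1-s)^p\ge ps/(1+ps)$ on $[0,1]$,
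$$
Z\ge Z_0:=\sum_j\frac{m(Hx)_j^2}{v+R}+\sum_j\frac{m\Omega_j(Hx)_j^2}{v+R+p(Hx)_j^2/H_{jj}}
=\sum_{i=1}^{2n}\frac{\inr{w_i,x}^2}{v+R+x^TR_ix}.
$$
Here $\sum w_iw_i^T=W$, and each $R_i$ has rank at most one and satisfies $0\preceq R_i\preceq pH$.

We have $(v+R)Z_0\le Q$ and $Z_0\le\tau$, so $Z_0\,x^TR_ix$ is bounded both by $pQ$ and by $\tau x^TR_ix$. Set $R_i'=pW$ if $\chi=1$, and $R_i'=\tau R_i$ otherwise. With $\lambda=\theta\rho\le1/2$,
$$
(v+R+x^TR_ix)(1-\lambda+\theta Z_0)\le(1-\lambda)v+x^TB_ix,
$$
where $B_i=(1-\lambda)H+\theta W+R_i+\theta R_i'$. By \eqref{eq:W},
$$
\tr B_i+4\|B_i\|\le(1-\lambda)\tr H+\lambda+C(\|H\|+\theta\chi),\qquad B_i\preceq C(1+\theta\tau)H .
$$
Apply Lemma \ref{lem:ratio} to each $i$ and sum. For $T=Z_0/(1-\lambda+\theta Z_0)$ and $u_0=2-v-\tr H=u+\gamma V$, this gives
$$
\E T\ge\rho\big(\lambda+(1-\lambda)u_0\big)-C\Delta,
$$
where
$$
\Delta=\|H\|+\theta\rho\chi+S,\qquad S=(1+\theta\tau)^\alpha\sum_jW_{jj}H_{jj}^\alpha .
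$$
Next, $e^{-\theta Z}\le e^{-\lambda}/(1-\lambda+\theta Z_0)=e^{-\lambda}(1-\theta T)/(1-\lambda)$. Therefore
\begin{equation}\label{eq:mgf}
\E e^{-\theta Z}\le e^{-\lambda}(1+\lambda-\lambda u_0+C\theta\Delta)\le\exp\big(\theta(C\Delta-\rho\gamma V-\rho u)\big).
\end{equation}

Note that $\rho\le1$ implies $\|H\|\le m^{-1/2}$. If $q=4$, then $\tau=\mu$ and $S\le\|H\|+\theta m\|H\|^2$, and both claims follow.

Let $q<4$. We show that $S$ is absorbed by the term $\rho\gamma V$. First, $m(H^2)_{jj}\le\mu gz_j$ and $\max z_j^{bp}\le(nV)^b$. Hence, by \eqref{eq:W} and \eqref{eq:room},
$$
\sum_jW_{jj}z_j^{bp}\le\mu g\sum_jz_j^{bp+1}+p\mu\gamma V(nV)^b\le C\bar\mu(1+V)^2 .
$$
Put $s=\alpha/(bp)=b(1-\alpha)/4$. H\"older's inequality gives
$$
\sum_jW_{jj}z_j^\alpha\le C\rho^{1-s}\bar\mu^s(1+V)^{2s}.
$$
Since $1+\theta\tau\le1+\theta\mu+4V$ and $\alpha+2s\le1-s$, setting $U=\rho(1+V)$ we obtain
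$$
S\le C\gamma\bar\mu^s\big[(1+\theta\mu)^\alpha U^{2s}+U^{\alpha+2s}\big].
$$
The exponents satisfy $\alpha/(1-2s)\le1$ and $s/(1-\alpha-2s)\le b/2$. By Young's inequality, for every $0<\eps<1$,
$$
S\le\eps\rho\gamma V+C_\eps\gamma(1+\theta\mu)\bar\mu^{b/2}.
$$
Choose $\eps$ so that the first term contributes at most $\rho\gamma V/2$ to $C\Delta$ in \eqref{eq:mgf}. Then \eqref{eq:crude} follows from $\chi\le1$, $\mu\le\sqrt m$ and $\bar\mu\le\sqrt n$. For \eqref{eq:fine}, use $\theta\rho\chi\le\theta m\|H\|^2+\theta\mu\,\rho\gamma V$. If $\kappa_1$ is small, the last term is absorbed by the other half of $\rho\gamma V$.
\endproof

\section{Resolvents of square matrices}\label{sec:square}
In this section $B$ is an $n\times n$ matrix that satisfies Assumption \ref{ass}, with rows $X_1,\dots,X_n$. For $s>0$ let
$$
K(s)=s(B^TB+s)^{-1},\qquad P(s)=s(BB^T+s)^{-1},\qquad f(s)=\tr K(s)=\tr P(s).
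$$
Define $K_i(s)$ and $f_i(s)$ in the same way as $K(s)$ and $f(s)$, with the $i$-th row deleted. Then $K_i-K$ is positive semidefinite and of rank at most one, and
\begin{equation}\label{eq:schur}
f\le f_i\le f+1,\qquad P_{ii}(s)=\frac s{s+X_i^TK_i(s)X_i}.
\end{equation}
The next result provides the initial position of the barrier when $N\le2n$. The point is that it holds for every $r\ge1$, with no logarithmic loss in $n$.

\begin{Theorem}\label{thm:square}
Let $1\le r\le n$, $\eta=r^2/n$, $K=K(\eta)$ and $f=f(\eta)$. Let $f_0>0$ solve $f_0(f_0+\eta)=r^2$.
\begin{description}
\item{1.} For every $p\ge1$, with probability at least $1-e^{-r}$, $\ \frac1n\sum_j(nK_{jj}/r)^p\le C_p$.
\item{2.} If $C(1+rn^{-\alpha})\le s\le r$, then $Pr(f>f_0+s)\le\exp(-cs^{3/2}r^{-1/2})$.
\end{description}
\end{Theorem}

We begin with bounds that are accurate up to constants.

\begin{Lemma}\label{lem:rough}
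For $0<s\le n$, $Pr(f(s)\le\sqrt{ns}/16)\le Ce^{-c\sqrt{ns}}$. Moreover, for all $i$ and $k\ge1$,
\begin{equation}\label{eq:mom}
\|nP_{ii}(\eta)\|_{L_k}+\|nK_{ii}(\eta)\|_{L_k}\le C(r+k).
\end{equation}
\end{Lemma}

\proof
Let $1\le y\le\sqrt{ns}/8$. If $f(s)\le y$, then at least $n/2$ indices satisfy $P_{ii}\le2y/n$. For each of them $X_i^TK_iX_i\ge sn/4y$ and $f_i\le y+1\le2y$. Conditioned on the other rows, $X_i^TK_iX_i$ has mean $f_i$. By Markov's inequality,
$$
Pr(f(s)\le y)\le\frac2n\sum_i\frac{8y^2}{sn}Pr(f_i(s)\le y+1)\le\frac14Pr(f(s)\le y+1).
$$
Iterating from $y=\sqrt{ns}/16$ proves the first claim, which is trivial if $\sqrt{ns}<16$.

For $\eta\le s\le n$ we have $K_i(\eta)/\eta\succeq K_i(s)/s$, so $P_{ii}(\eta)\le s/X_i^TK_i(s)X_i$. By the first claim and Lemma \ref{lem:sb}, the denominator is at least $c\sqrt{ns}$ with probability at least $1-Ce^{-c\sqrt{ns}}$. Thus $Pr(nP_{ii}(\eta)>Cy)\le Ce^{-cy}$ for $r\le y\le n$. The same holds for $y>n$ because $P_{ii}\le1$. This gives the moment bound for $P_{ii}$, and transposing $B$ gives it for $K_{ii}$.
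\endproof

\noindent{\bf Proof of Theorem \ref{thm:square}.}
Part 1 follows from \eqref{eq:mom} and Markov's inequality for the moment of order $k=\max\{p,r\}$. Also, $\|f\|_{L_k}\le C(r+k)$, and hence
\begin{equation}\label{eq:expf}
\E e^{\theta f}\le e^{C\theta r}\qquad\text{for }0\le\theta\le c .
\end{equation}

For part 2 we use the self-consistent equation under an exponential tilt, in the spirit of \cite{Cha}. Fix a small $\theta\ge0$ and put $\delta=r^{-1}+n^{-\alpha}$,
$$
\phi=e^{\theta f},\qquad\phi_i=e^{\theta f_i},\qquad T_i=\frac{\eta+X_i^TK_iX_i}{\eta+f_i}.
$$
By \eqref{eq:schur}, $f(f+\eta)\le\eta\sum_i1/T_i$. We claim that
\begin{equation}\label{eq:tilt}
\E(\phi/T_i)\le\big(1+C(\theta^2+\delta)\big)\E\phi .
\end{equation}
Write $1/T_i=1+(1-T_i)+(T_i-1)^2/T_i$ and let $h(y)=\min\{|y|,y^2\}$. Since $\E\phi_i(1-T_i)=0$ and $0\le\phi_i-\phi\le\theta\phi_i$,
$$
\E\phi(1-T_i)\le\theta\,\E\phi_i|1-T_i|\le\E\phi_i\big(\theta^2+h(T_i-1)\big).
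$$
On $\{T_i\ge\kappa_0\}$ one has $(T_i-1)^2/T_i\le h(T_i-1)/\kappa_0$. On $\{T_i<\kappa_0\}$ one has $\eta<f_i$ and $X_i^TK_iX_i<\kappa_0f_i$, and
$(T_i-1)^2/T_i\le1/T_i\le2f_iP_{ii}/\eta$. By the Cauchy-Schwarz inequality, Lemma \ref{lem:sb} and \eqref{eq:mom}, the contribution of the latter event is at most
$$
\frac C\eta\|P_{ii}\|_{L_2}\big(\E f_i^2e^{(2\theta-c)f_i}\big)^{1/2}\le\frac{Cr}{n\eta}=\frac Cr .
$$
Since $1\le\phi\le\phi_i\le2\phi$, it remains to show that $\E\phi h_i\le C\delta\,\E\phi$, where $h_i\le2$ is the expectation of $h(T_i-1)$ with respect to $X_i$ alone.

Split $T_i-1$ into its off-diagonal and diagonal parts. The first has conditional variance at most $2/f_i$. For the second, use $h(y)\le|y|^{1+\alpha}$ and the von Bahr-Esseen inequality. As $h(y+y')\le4h(y)+4h(y')$ and $\tr(K_i-K)\le1$,
$$
h_i\le\frac Cf+\frac C{f^{1+\alpha}}\Big(1+\sum_jK_{jj}^{1+\alpha}\Big).
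$$
By Lemma \ref{lem:rough} and part 1, $h_i\le C\delta$ outside an event of probability at most $Ce^{-cr}$. By \eqref{eq:expf} and the Cauchy-Schwarz inequality, the integral of $\phi$ over that event is at most $C/r$ when $\theta$ is small enough. This proves \eqref{eq:tilt}.

Let $\bar f=\E\phi f/\E\phi=\frac d{d\theta}\log\E e^{\theta f}$. By Jensen's inequality and \eqref{eq:tilt},
$$
\bar f(\bar f+\eta)\le\big(1+C(\theta^2+\delta)\big)f_0(f_0+\eta).
$$
Since $f_0\le r$, it follows that $\bar f\le f_0+Cr(\theta^2+\delta)$. Integrating in $\theta$,
$$
\log\E e^{\theta(f-f_0)}\le C\theta(\theta^2r+1+rn^{-\alpha}),
$$
and part 2 follows by taking $\theta=c\sqrt{s/r}$.
\endproof

\section{The barriers and the choice of their positions}\label{sec:barriers}

\subsection{The lower barrier}\label{sec:lower}
We keep the notation of Section \ref{sec:row}, and set
$$
\Gamma=Nv\sqrt{N/n},\qquad\omega_N=\Gamma^{1/3}+\gamma Nv,\qquad
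\cD_N=\frac{(\sqrt N-\sqrt n)^2-\lambda_{\min}(M_N)}v .
$$
Thus $\cD_N=Nv-\lambda_{\min}(M_N)/v$. For fixed $n$, both $v$ and $\omega_N$ increase with $N$. Let $\kappa=3/2$ if $q=4$, and $\kappa=1$ if $q<4$.

\begin{Theorem}\label{thm:lower}
There are $c_*,t_*>0$, depending only on $q,L,\nu$, such that
$Pr(\cD_N>t\omega_N)\le\exp(-c_*t^\kappa)$ for every $t\ge t_*$.
\end{Theorem}

We fix $n$ and argue by induction, assuming the claim for $\cD_k$ whenever $n<k<N$. When $N=n+1$ nothing is assumed. We shall choose a small constant $c_1$, then $c_*$, and then a large $t_*$, for which $c_1t_*^\kappa\ge1$ and $c_*t_*^\kappa\ge1$. The constants $c,C$ do not depend on these three.

Put $\omega=t\omega_N$. Since $\cD_N\le Nv$, we may assume that $\omega<Nv\le\Gamma$; in particular, $\Gamma\ge1$ and $\omega\ge t$. Let
$$
\theta=c_1t^\kappa/\omega,\qquad m_0=\lceil8\sqrt{\Gamma\omega}\rceil .
$$
For both values of $\kappa$,
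\begin{equation}\label{eq:par}
\theta\le c_1\sqrt{\omega/\Gamma}\le c_1,\qquad8\omega\le m_0\le9\sqrt{\Gamma\omega},\qquad\sqrt{m_0}\le3\omega t^{-3/4}.
\end{equation}

The process starts at $k_0=n$ if $N\le2n$, and at $k_0=0$ otherwise. At time $k\ge k_0$ we write $m=N-k$ for the number of remaining rows. In both cases $m\le4Nv$, and therefore $\theta m\gamma\le4$.

\begin{Definition}
For $\ell<\lambda_{\min}(M_k)/v$ let
$$
H=(M_k/v-\ell)^{-1},\qquad F_k(\ell)=Nv-\ell-m\big(2-v-\Psi(H)\big).
$$
Set $a_m=Nv-m+\omega\sqrt{m/m_0}$ if $m\ge m_0$, and $a_m=\infty$ if $m<m_0$. Let $D_k$ be the infimum of $F_k(\ell)$ over those $\ell$ that also satisfy $\ell\le a_m$.
\end{Definition}

One should think of $\ell$ as the barrier, of $u=2-v-\Psi(H)$ as its expected speed, and of $D_k$ as a prediction of $\cD_N$. Indeed, $D_N=\cD_N$.

\begin{Lemma}\label{lem:start}
If $t_*$ is large enough, then $Pr(D_{k_0}>\omega/4)\le2\exp(-ct^\kappa)$.
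\end{Lemma}

\proof
Take $\ell=Nv-(N-k_0)<0$, for which $F_{k_0}(\ell)=(N-k_0)(\Psi(H)+v-1)$. If $k_0=0$, then $H=gI$, $\tr H=1-v$ and $V=1$. Hence $D_0\le N\gamma\le4\omega/t$.

If $k_0=n$, apply Theorem \ref{thm:square} to the first $n$ rows, with $\eta=-v\ell=v^2\sqrt{nN}$. One checks that $f_0=nv$, $nv\le r\le2nv$, $\tr H=(1-v)f/f_0$ and $z_j=K_{jj}/v\le2nK_{jj}/r$. Also $N-n\le2Nv\le4nv$, and so
$$
D_n\le4(f-f_0)_++2\gamma NvV .
$$
By part 2 with $s=\omega/32$, the first term is at most $\omega/8$, except with probability $\exp(-c\omega^{3/2}\Gamma^{-1/2})\le\exp(-ct^{3/2})$. The second term vanishes if $q=4$. If $q<4$, then by part 1 it is at most $C\omega/t$, except with probability $e^{-r}\le e^{-t/2}$.
\endproof

For $k_0\le k<N$ the function $F_k$ is strictly convex and tends to infinity at both ends of its domain. Let $\ell_k$ be its minimizer under the \emph{next} constraint, $\ell\le a_{m-1}$. From now on $H$, $u$, $\rho$ and $\mu$ refer to $\ell=\ell_k$. Since $F_k'(\ell_k)=\rho-1$, we have $\rho\le1$, and $\rho<1$ is possible only if $m>m_0$ and $\ell_k=a_{m-1}$. In particular, Theorem \ref{thm:step} applies, conditionally on $X_1,\dots,X_k$. Let $\cE_k$ be $2/m$ plus either one of its bounds on $\cE$; the choice will be made below and depends only on $X_1,\dots,X_k$.

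\begin{Lemma}\label{lem:super}
For $k_0\le k<N$,
$$
\E_ke^{\theta D_{k+1}}\le e^{\theta\cE_k}\Big(e^{\theta D_k}+\frac{\one_{\{m>m_0\}}}m\exp\Big(-\frac{\theta\omega}3\sqrt{m/m_0}\Big)\Big).
$$
\end{Lemma}

\proof
The point $\ell_k$ is admissible for $D_{k+1}$. By the Sherman-Morrison formula, with $x=X_{k+1}$,
$$
D_{k+1}\le F_{k+1}(\ell_k)=F_k(\ell_k)+u-(1-1/m)Z .
$$
Theorem \ref{thm:step}, Jensen's inequality and $\rho u\le2$ give
$$
\E_ke^{\theta D_{k+1}}\le e^{\theta(\cE_k+J)},\qquad J=F_k(\ell_k)+(1-\rho)u .
$$
If $\rho=1$, then $J=\min F_k\le D_k$ and we are done.

Otherwise, let $h=a_{m-1}-a_m=1-\omega(\sqrt m-\sqrt{m-1})/\sqrt{m_0}\in[0,1]$. By convexity,
$$
J_0:=F_k(\ell_k)+(1-\rho)h\le D_k .
$$
If $u\le h$, then again $J\le D_k$. If $u>h$, then $J\le J_0+(u-h)$, and
$$
J_0\le F_k(\ell_k)+h=m(1-h)-\omega\sqrt{m/m_0}-m(u-h)\le-\frac\omega3\sqrt{m/m_0}-m(u-h).
$$
Average the two bounds on $J_0$ with weights $1-1/m$ and $1/m$. This yields
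$$
J\le\Big(1-\frac1m\Big)D_k-\frac1m\cdot\frac\omega3\sqrt{m/m_0},
$$
and the convexity of the exponential completes the proof.
\endproof

The induction hypothesis is used only in the next lemma, to keep the barrier away from the spectrum.

\begin{Lemma}\label{lem:errors}
If $c_1$ is small enough and $t_*$ is large enough, the $\cE_k$ can be chosen so that
$Pr\big(\sum_k\cE_k>\omega/2\big)\le C\exp(-2c_*t^\kappa)$.
\end{Lemma}

\proof
Call a time $k$ \emph{late} if $m\le m_0$. If $m>m_0$, call it \emph{good} when
\begin{equation}\label{eq:good}
\lambda_{\min}(M_k)/v\ge Nv-m+m^2/(16\Gamma),
\end{equation}
and \emph{bad} otherwise.

A time $k\le n$ is never bad, because then $m-Nv=\sqrt{nN}-k\ge v\sqrt{nN}\ge m^2/(16\Gamma)$. For $k>n$ we use the identity
$$
\frac{(\sqrt k-\sqrt n)^2}v-(Nv-m)=\frac{\sqrt{n/N}}v(\sqrt N-\sqrt k)^2 ,
$$
whose right-hand side is at least $m^2/(4\Gamma)$. At a bad time, therefore, $\cD_k>3m^2/(16\Gamma)\ge12t(m/m_0)^2\omega_k$. By the induction hypothesis,
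\begin{equation}\label{eq:bad}
Pr(k\text{ is bad})\le\exp\big(-2c_*t^\kappa(m/m_0)^2\big).
\end{equation}

At a good time,
$$
\ell_k\le Nv-m+1+\omega\sqrt{m/m_0}\le Nv-m+m^2/(32\Gamma),
$$
so \eqref{eq:good} gives $\|H\|\le32\Gamma/m^2$. Hence $\bar\mu\le32Nv/m$, and $\theta\mu\le4c_1\le\kappa_1$ if $c_1$ is small. We may thus use \eqref{eq:fine}. Since $m\le4Nv\le4\Gamma$ and $\theta\Gamma\le m$,
$$
\sum_{k\text{ good}}\cE_k\le C\sum_{m_0<m\le4Nv}\Big(\frac\Gamma{m^2}+\gamma\sqrt{\frac{Nv}m}\Big)\le C\Big(\frac\Gamma{m_0}+\gamma Nv\Big)\le\frac{C\omega}t .
$$

At the other times we use \eqref{eq:crude}. By \eqref{eq:par}, $m_0^{-1/2}\le3t^{-3/4}\omega/m_0$ and $\theta\le9c_1\omega/m_0$. If $q<4$, then also $\theta\sqrt{m_0}\le3t^{1/4}$, and by \eqref{eq:room} and $\omega\ge t\gamma Nv$,
$$
\frac{\gamma m_0}\omega\le9\Big(\frac{\gamma\sqrt{N/n}}t\Big)^{1/2}\le9n^{-b/2}t^{-1/2}.
$$
Consequently,
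$$
\cE_k\le C(c_1+t^{-1/4})\frac\omega{m_0}\Big(\sqrt{\frac{m_0}m}+\sqrt{\frac m{m_0}}\Big).
$$
The late times contribute at most $C(c_1+t^{-1/4})\omega$. So, if $c_1$ is small and $t_*$ is large, the late and good times together contribute at most $\omega/4$. Finally, by \eqref{eq:bad},
$$
\E\sum_{k\text{ bad}}\cE_k\le\frac{C\omega}{m_0}\sum_{m>m_0}\sqrt{\frac m{m_0}}\,e^{-2c_*t^\kappa(m/m_0)^2}\le C\omega e^{-2c_*t^\kappa},
$$
and Markov's inequality concludes the proof.
\endproof

\noindent{\bf Proof of Theorem \ref{thm:lower}.}
Since $\theta\omega\ge1$, the additive terms in Lemma \ref{lem:super} sum to at most $C$. Iterating that lemma on the event ${\cal A}=\{D_{k_0}\le\omega/4\}$, and using $\cE_k\ge0$,
$$
\E\,\one_{\cal A}\exp\Big(\theta D_N-\theta\sum_k\cE_k\Big)\le e^{\theta\omega/4}+C .
$$
Combining this with Lemma \ref{lem:start} and Lemma \ref{lem:errors},
$$
Pr(\cD_N>\omega)\le Ce^{-c_1t^\kappa/4}+2e^{-ct^\kappa}+Ce^{-2c_*t^\kappa}.
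$$
Take $c_*=\min\{c_1/8,c/2\}$. For $t_*$ large enough the right-hand side is at most $e^{-c_*t^\kappa}$, which completes the induction.
\endproof

\subsection{The upper barrier}\label{sec:upper}
Here $q>4$ and $N\ge n$, and the notation of Section \ref{sec:lower} is no longer in force. Let $E_k=(\sqrt k+\sqrt n)^2$.

\begin{Theorem}\label{thm:upper}
If $w\ge C\sqrt N$, then
$$
Pr\big(\lambda_{\max}(M_N)>E_N+6w\big)\le Ce^{-cw^2/N}+C\min\big\{w^{1-q/4},(nN+w^2)w^{-q/2}\big\}.
$$
\end{Theorem}

\proof
Set $\bar N=N+w$, $m=\bar N-k$, $v=1+\sqrt{n/\bar N}\le2$ and $\Phi_*=1-1/v$. For $0\le\Phi<1-1/(2v)$ define
$$
\psi(\Phi)=v+\frac{v^2(\Phi-\Phi_*)}{1-2v(\Phi-\Phi_*)} .
$$
On this interval $\Phi<3/4$, the function $\psi$ is convex and increasing, $\psi(\Phi)\ge1/(1-\Phi)$ and $\psi'\ge4/9$. Moreover, if $Y\ge0$ and $2\sqrt{\psi'(\Phi)}\,Y<1$, then $\Phi+Y$ is in the interval and
\begin{equation}\label{eq:psi}
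\psi(\Phi+Y)-\psi(\Phi)=\frac{\psi'(\Phi)Y}{1-2\sqrt{\psi'(\Phi)}\,Y}.
\end{equation}
Let $F_k(\ell)=\ell+m\psi(\tr(\ell-M_k)^{-1})$, for those $\ell>\lambda_{\max}(M_k)$ at which this is defined. Put
$$
a_m=E_{\bar N}+w-mv,\qquad U_k=\inf_{\ell\ge a_m}F_k(\ell).
$$
Taking $\ell=a_{\bar N}$, for which $n/\ell\le\Phi_*$, shows that $U_0\le E_{\bar N}+w$. Clearly $U_N\ge\lambda_{\max}(M_N)$. Also, $a_m\ge E_k+w$, because $k\mapsto E_k$ is concave and has slope $v$ at $\bar N$.

For $0\le k<N$ let $\ell_k$ minimize $F_k$ over $\ell\ge a_{m-1}=a_m+v$. Set
$$
G=(\ell_k-M_k)^{-1},\qquad\Phi=\tr G,\qquad W=m\psi'(\Phi)G^2,\qquad\rho=\tr W .
$$
Since $F_k'(\ell_k)=1-\rho$, we have $\rho\le1$, and thus $\|G\|_{HS}^2\le3/m$. Either $\rho=1$ or $\ell_k=a_{m-1}$, and in both cases convexity gives $F_k(\ell_k)\le U_k+(1-\rho)v$.

For $x=X_{k+1}$ put $R=x^TGx$ and $Q=x^TWx$. Call the row \emph{regular} if $R\le\Phi+1/8$ and $Q\le m/48$. Apply Theorem \ref{thm:fuk} to the diagonal part of $R-\Phi$, and \eqref{eq:quad} to its off-diagonal part and to $Q$. This shows that the conditional probability that the row is not regular is at most
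\begin{equation}\label{eq:irr}
C\Big(m^{-q/2}+\sum_jG_{jj}^{q/2}\Big).
\end{equation}

For a regular row, $1-R\ge1/8$. Hence $\ell_k$ remains above the spectrum, and $\Phi$ increases by $Y=x^TG^2x/(1-R)$. Here $2\sqrt{\psi'}\,Y\le3\psi'Y\le24Q/m\le1/2$. Let $T_k=m(\psi(\Phi+Y)-\psi(\Phi))$ for a regular row, and $T_k=0$ otherwise. By \eqref{eq:psi},
$$
0\le T_k\le16Q,\qquad T_k\le\frac Q{1-\Phi}+CQ|R-\Phi|+\frac{CQ^2}m .
$$
By \eqref{eq:quad}, $\E_kT_k\le\rho\psi(\Phi)+Cm^{-1/2}$, and $Y_k=T_k-\E_kT_k$ satisfies $\E_k|Y_k|^{q/2}\le C$. Thus, for a regular row,
$$
U_{k+1}\le F_k(\ell_k)-(1-\rho)\psi(\Phi)+Y_k+Cm^{-1/2}.
$$
If $\rho=1$ or $\psi(\Phi)\ge v$, the first two terms add up to at most $U_k$. Otherwise $\ell_k=a_{m-1}$ and $F_k(\ell_k)\le E_{\bar N}+w+v$. In either case,
$$
U_{k+1}\le\max\{U_k,E_{\bar N}+w+2\}+Y_k+Cm^{-1/2}.
$$
Note that $E_{\bar N}\le E_N+2w$. If all the rows are regular, it follows that
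$$
\lambda_{\max}(M_N)\le E_N+3w+C\sqrt N+2\max_k\Big|\sum_{j<k}Y_j\Big| .
$$
Therefore, by Theorem \ref{thm:fuk} and \eqref{eq:irr},
\begin{equation}\label{eq:up}
Pr\big(\lambda_{\max}(M_N)>E_N+6w\big)\le2e^{-cw^2/N}+CNw^{-q/2}+C\sum_{k<N}\E\sum_jG_{jj}^{q/2}.
\end{equation}

We use \eqref{eq:up} twice. First, $\sum_jG_{jj}^{q/2}\le\|G\|_{HS}^{q/2}\le Cm^{-q/4}$, and these bounds sum over $k$ to at most $Cw^{1-q/4}$. As $N\le w^2$, this proves the first estimate of the theorem.

Second, apply that estimate with $w/12$ to the first $k$ rows, transposed if $k<n$. It shows that $\lambda_{\max}(M_k)\le E_k+w/2$, except with probability $p_1\le Ce^{-cw^2/N}+Cw^{1-q/4}$. On this event $\|G\|\le2/w$, because $\ell_k\ge E_k+w$. Hence
$$
\E\sum_jG_{jj}^{q/2}\le Cnw^{-q/2}+Cp_1m^{-q/4},
$$
and substituting into \eqref{eq:up} proves the second estimate.
\endproof

\subsection{Proofs of Theorems A and B}
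\noindent{\bf Proof of Theorem A.}
We have $Nv=\sqrt N(\sqrt N-\sqrt n)$ and $s_{\min}^2(A)=(\sqrt N-\sqrt n)^2(1-\cD_N/Nv)$, in the notation of Section \ref{sec:lower}. Thus $\cD_N\le t\omega_N$ implies that $s_{\min}(A)\ge\sqrt N-\sqrt n-t\omega_N/\sqrt N$. Since
$$
\omega_N/\sqrt N=\sigma+\gamma(\sqrt N-\sqrt n),
$$
both parts follow from Theorem \ref{thm:lower}. The range $t<t_*$ is covered by increasing the constant in front of the exponential.
\endproof

\noindent{\bf Proof of Theorem B.}
Apply Theorem \ref{thm:upper} with $w=t\sqrt N/3$. Then $E_N+6w\le(\sqrt N+\sqrt n+t)^2$ and $w^2\le nN$. Bounded values of $t$ are again covered by the constant.
\endproof

\noindent{\bf Proof of the Sharp Quantitative Bai-Yin Theorem.}
We may assume that $\eps\sqrt n\ge1$. Use Theorem B with $t=\eps\sqrt n$. The lower bound is trivial if $N=n$. If $N>n$, use part 1 of Theorem A with $t=\eps n^{2/3}$, noting that $\sigma\le n^{-1/6}$.
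\endproof

\subsection{Sharpness}\label{sec:examples}
In the examples below the entries are i.i.d.\ and symmetric, and their $q$-th moments are bounded independently of $N$ and $n$.

\medskip
\noindent{\bf The probability when $q>4$.} Let $\xi^2=11\sqrt{nN}$ with probability $(11\sqrt{nN})^{-q/2}$, and let $\xi^2$ otherwise take the constant value that makes $\E\xi^2=1$. With probability at least $c(nN)^{1-q/4}$ some entry is large. Its column then has squared norm at least $N+9\sqrt{nN}>(\sqrt N+2\sqrt n)^2$. As for the other term, the first column of a gaussian matrix has norm greater than $\sqrt N+2\sqrt n$ with probability at least $e^{-Cn}$.

\medskip
\noindent{\bf The error when $2<q<4$.} Let $N=2n$. If $q\ge10/3$, the error in Theorem A is of the order of $\sigma$, which is attained by the gaussian matrix. If $q<10/3$, fix a large $\Lambda$ and put $h=(\Lambda\sqrt n)^{2-q}$. Let $|\xi|=\Lambda\sqrt n$ with probability $(\Lambda\sqrt n)^{-q}$, and otherwise let $\xi$ be gaussian, with the variance that makes $\E\xi^2=1$. That variance is at most $1-h/2$. With probability tending to $1$, at most $3hn/\Lambda^2$ columns contain an entry of the first type. Deleting them leaves a gaussian matrix and can only increase $s_{\min}$, so
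$$
s_{\min}(A)\le(1-h/4)\big(\sqrt N-\sqrt n+3h\sqrt n/\Lambda^2+O_P(n^{-1/6})\big).
$$
Since $h\sqrt n\gg n^{-1/6}$, this is at most $(1-h/8)(\sqrt N-\sqrt n)$ with probability tending to $1$. Thus the relative error $n^{1-q/2}$ is attained, in agreement with \cite{BLX}.

\medskip
\noindent{\bf The range of $N$ when $2<q<4$.} By \eqref{eq:room}, the error in part 2 of Theorem A is $o(\sqrt n)$ for fixed $t$. Now let $|\xi|=N^{1/q}$ with probability $1/N$, and let $|\xi|$ be constant otherwise. With probability at least $1/4$ the first column has no large entry, and then
$s_{\min}^2(A)\le N-N^{2/q}+1$. If $N\gg n^{q/(4-q)}$, then $N^{2/q}\gg\sqrt{nN}$, and no bound of the form $s_{\min}(A)\ge\sqrt N-C\sqrt n$ holds with high probability.

\end{document}
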